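# Deterministic binary interactive coding at error rate 1/6 − ε, with rate Θ(ε), in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gupta and Zhang gave a randomized scheme that protects any $n$-bit protocol against a $1/6-\varepsilon$ fraction of bit flips, using $O_\varepsilon(n)$ bits and near-linear time. We give a uniform deterministic scheme that never errs, uses $O(n/\varepsilon)$ bits, and still runs in near-linear time. For deterministic schemes this length is optimal up to an absolute constant. Without a time bound, we show that the optimal length for $e$ flips is $6e+\Theta(n)$.

## 1. Introduction

Let $\pi_0$ be an $n$-bit protocol in which Alice and Bob alternate. Any protocol can be put in this form by doubling its length. A *coding scheme* has a fixed length $N$ and a fixed speaking order. An adversary flips some of the bits, and both parties must output the transcript of $\pi_0$. In running times, evaluating the next-bit function of $\pi_0$ on a stored transcript counts as one step.

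### Previous results

No binary scheme tolerates a $1/6$ fraction of flips [EGH16]. Constant-rate schemes reached resilience $1/8-\varepsilon$ [BR11] and then $5/39-\varepsilon$ [EKS20]. Ghaffari and Haeupler [GH14] made $1/8-\varepsilon$ efficient, using randomness or non-uniformity. Gupta and Zhang reached $1/6-\varepsilon$, first with communication polynomial in the input length [GZ22].

The best result I know is their later scheme [GZ23], which has length $O_\varepsilon(n)$ and time $\tilde O_\varepsilon(n)$. It is randomized, with failure probability $\exp(-\Omega(\varepsilon n/\log^4 n))$. Its length is $\Omega(n/\varepsilon^3)$ even before the steps that make it efficient.

Dittmer and Ostrovsky [DO26] and Wang [Wan26] recently constructed explicit good tree codes. Wang also decodes efficiently, from a $1/6144$ fraction of symbol errors in every suffix. In Schulman's scheme [Sch96], this gives efficient deterministic coding for a small constant error rate.

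### New results

**Theorem 1.** There is an absolute constant $C$ such that, for all $n\ge1$ and $0<\varepsilon<1/6$, every $n$-bit protocol has a deterministic coding scheme of length $N\le Cn/\varepsilon$ that is correct under every pattern of at most $(1/6-\varepsilon)N$ flips. The scheme is uniform and runs in time $N\operatorname{polylog}N+O_\varepsilon(1)$.

**Theorem 2.** For all $n\ge1$ and $e\ge0$, every $n$-bit protocol has a deterministic scheme of length at most $6e+Cn$ that tolerates $e$ flips. For even $n\ge4$, some $n$-bit protocol requires length at least $6e+n$ in every such scheme.

Theorem 1 improves [GZ23] in two ways. It removes the randomness and the error probability, and it gives rate $\Omega(\varepsilon)$. By Theorem 2, a deterministic scheme of resilience $1/6-\varepsilon$ needs $N\ge(n-6)/(6\varepsilon)$. The constant $C$ is very large, and I make no attempt to optimize it.

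### Method and credit

Section 3 builds a protocol for exchanging constant-size values. It is exactly tight at error rate $1/6$, and it gains a fixed surplus whenever a party reads a value. This surplus pays for the losses in the outer layers, so their parameters need not depend on $\varepsilon$. Section 4 turns the protocol into a coding scheme, and Section 5 makes the scheme efficient.

Several ideas come from earlier work:

- Questions, answers at relative distance $2/3$, and the form of the potential come from [GZ22, GZ23].
- Describing transcripts by pointers comes from [BR11].
- Running a slow scheme on short windows comes from [BK12, GH14].
- List decoding under a suffix condition comes from [BE14].
- Section 5 adapts the scale-dependent shifts of [DO26, Wan26] to list decoding. It does not rely on their theorems.
- The lower bound is Berlekamp's argument [Ber68].

We use three published results.

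**(T1) Tree codes [Sch96].** For every finite $\Gamma$ and $\gamma>0$, there is a map $\mathrm{TC}$ from $\Gamma^*$ to a finite alphabet with the following property. If two sequences of length $t$ first differ at position $d$, then their length-$i$ prefixes have equal images for at most $\gamma(t-d+1)$ values $i\in[d,t]$.

**(T2) Synchronization strings [HS17].** For every $\gamma>0$, there are arbitrarily long strings $s$ over a fixed finite alphabet with the following property. Within any interval of $\ell$ positions, a sequence of pairs $(i,j)$ that increases strictly in both coordinates, with $i\ne j$ and $s_i=s_j$, has at most $\gamma\ell$ members.

**(T3) Reed–Solomon list recovery [Sud97, Ale05].** Fix a constant $E$ and let $\mathbb F=\mathrm{GF}(2^m)$. Take at most $Ed$ points in $\mathbb F^2$, whose first coordinates may repeat, and let $a^2\ge4Ed^2$. Only $O_E(1)$ polynomials of degree less than $d$ pass through at least $a$ of the points. They can be listed in time $d\cdot\operatorname{poly}(m,\log d)$. In characteristic two the required root finding, and hence the algorithm, is deterministic.

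## 2. Rateless schemes

We work with infinite alternating protocols. A party's *strategy* gives its next bit after every transcript at which it speaks. Two strategies determine an infinite transcript $T$. A string consistent with both strategies is a prefix of $T$.

**Definition.** A *rateless scheme*, with constants $\kappa,\eta>0$ and loss $f$, gives for each $N$ a deterministic $N$-bit protocol with a fixed speaking order. Each party $P$ outputs:

- a set $X_P$ of at most $N$ nonempty strings, consistent with its strategy and closed under taking nonempty prefixes;
- a string $O_P$, which is empty or belongs to $X_P$.

Let $a_P$ be the number of prefixes of $O_P$ in $X_A\cap X_B$. For all strategies, every pattern of any number $e$ of flips, and both parties $P$, we require

$$2a_P-|O_P|\ \ge\ \frac{N-6e}{\kappa}+\eta\,(|X_A|+|X_B|)-f(N).\tag{1}$$

**Proposition A.** There is a rateless scheme with loss $O(1)$ and running time $2^{2^{O(N)}}$.

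**Proposition B.** A rateless scheme with loss $o(N)$ and time $\tau(N)$ yields one with loss $o(N)$ and time $N\operatorname{polylog}(N)\cdot\tau(\lceil\log_2N\rceil^4)$.

**Proof of Theorem 2.** Extend $\pi_0$ by zeros. Since $a_P\le|O_P|$, the first $n$ bits of $O_P$ are correct whenever $(N-6e)/\kappa-f(N)\ge n$. Proposition A now gives the upper bound.

For the lower bound, let the parties exchange $k=n/2$ input bits each. Fix Bob's input and leave his messages intact. For Alice's first $k-2$ bits, deliver the majority bit among her inputs that have needed no flip so far. At least four inputs survive.

Choose three of them and give each $e+1$ lives. An input loses a life whenever its bit differs from the delivered bit. While three are alive, deliver their majority bit. While two are alive, deliver the bit of one with the fewest lives.

Each bit removes at most one life, and two inputs remain alive until only one life is left in total. Bob cannot distinguish living inputs. So Alice must send at least $(k-2)+(3e+2)=k+3e$ bits, and the same holds for Bob. ∎

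**Proof of Theorem 1.** Apply Proposition B four times to Proposition A. The innermost length is $w=O((\log\log\log\log N)^4)$, so $2^{2^{O(w)}}=O(\log N)$. The total time is therefore $N\operatorname{polylog}N$, and $\kappa$ is an absolute constant.

Take $N=\lceil\kappa n/\varepsilon\rceil$. For $n\ge n_0(\varepsilon)$ we have $f(N)\le5\varepsilon N/\kappa$, so $(N-6e)/\kappa-f(N)\ge\varepsilon N/\kappa\ge n$. For smaller $n$, use Proposition A directly at length $O(n/\varepsilon)$, which takes time $O_\varepsilon(1)$. ∎

## 3. Exchanging registers

Each party holds a *register* with a value in a finite set $\Sigma$. In alternating *steps*, one party sends the other an $M$-bit word. The receiver may *read* a value with a weight in $(0,2]$, and may then overwrite its own register. A read is *true* if its value equals the sender's register.

Let $\alpha_t$ be three times the fraction of bits flipped in step $t$. For an interval $I$ of steps, define:

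- $S(I)=\sum_{t\in I}(1/2-\alpha_t)$;
- $R(I)$, the number of reads by both parties;
- $\sigma_P(I)$, the weight of $P$'s true reads minus the weight of its false reads.

**Lemma 3.** Put $h=10^{-3}$ and $\lambda=1.5h^2$. For every $\Sigma$ with $|\Sigma|\ge3$, there are constants $M,\Delta$ and a deterministic protocol such that, for each party $P$ and each interval $I$ containing $k$ overwrites,

$$\sigma_P(I)\ge S(I)+\lambda R(I)-\Delta(k+1).$$

It is essential that $\lambda$ does not depend on $\Sigma$. The rest of this section proves the lemma.

### 3.1 Words

Fix a tree with leaf set $\Sigma$, internal degrees three, and edges of length four. Each party has a *pebble* at a point of this tree, initially an internal vertex. Its *question* is $(p,u)$, where $p$ is its register and $u$ is the vertex nearest its pebble. Ties are broken by a fixed rule.

A party is *unsure* if $u$ is internal. Otherwise it is *sure*, with *guess* $u$. A sure party is *right* if its guess is the other party's register, and *wrong* otherwise.

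We define words as $\pm1$ random variables with rational joint probabilities. Realizing them on a uniform space of size $M$ makes them $M$-bit strings. We use the metric

$$\delta(c,c')=3\Pr[c\ne c']=1.5(1-\mathbb E\,cc').$$

For each question $(p,u)$ there is a *plain word* $D(p,u)$ of mean $h$. For each neighbor $w$ of $u$ there is a *full answer* $F(p,u,w)$ of mean $-20h$. Each question also has an *answer set* and a variable $Z(p,u)$:

- If $u$ is internal, let $Z(p,u)$ be a sign of mean $-60h$. A uniformly chosen one of the three full answers equals $-Z(p,u)$, and the other two equal $Z(p,u)$. These three words form the answer set.
- If $u$ is a leaf, the answer set is $\{D(u,p),F(p,u,w)\}$. The product of these two words has mean $-0.4$, and $Z(p,u)$ is their average.

The answer sets and the remaining plain words are mutually independent.

For $y,g\in\Sigma$ with $y\ne u$, there is also a *light answer* $L(p,u;y,g)$ to the question $(p,u)$. Conditionally on all the words above, the light answers are independent, with means

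$$h+0.8\,(D(y,g)-h)-0.15\,(Z(p,u)-\mathbb EZ(p,u)).$$

Plain words and light answers are called *signed*. The *signature* of $D(p,u)$ is $(p,u)$, and that of $L(p,u;y,g)$ is $(y,g)$.

Distinct plain words and full answers have nonpositive covariances. The variable $Z(p,u)$ has variance at most $1$. Its covariance is at least $0.29$ with each word in its answer set, and zero with all other plain words and full answers. Expanding covariances gives:

- **(D1)** Words with different signatures have distance at least $1.46$, and at least $1.5-\lambda$ if one of them is plain.
- **(D2)** A signed word and a full answer have distance at least $1.5+20\lambda$.
- **(D3)** Distinct full answers have distance at least $1.5-400\lambda$. Distances within an answer set are $2$ for an internal vertex and $2.1$ for a leaf.
- **(D4)** $L(p,u;y,g)$ is within $0.3$ of $D(y,g)$, and at distance at least $1.565$ from the answer set of $(p,u)$.

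### 3.2 Rules

Suppose a party with register $y$ receives the word $r$.

**An unsure party at vertex $u$** uses the following *signals*.

- Each $F(y,u,w)$ has radius $1$ and target $w$.
- Each word with signature $(p,\cdot)$ has target $p$. Its radius is $0.56$ if it is a light answer to $(y,u)$, and $1/2+20\lambda$ otherwise.

The party picks a signal maximizing its radius minus its distance to $r$. If this amount is positive, it moves its pebble that far toward the target. It replies with the plain word of its new question.

**A sure party with guess $g$** calls a word *friendly* if it has signature $(g,\cdot)$, or if it is $F(p,u,w)$ with $u\ne g$ and $w$ pointing toward $g$. Friendly words have radii:

- $1+2\lambda$ for $D(g,y)$;
- $1/2+10\lambda$ for the other signed words;
- $0.49$ for full answers.

Let $\mu(r)=\min_c(\delta(r,c)-\operatorname{rad}c)$, over friendly $c$. If $1+2\lambda-\delta(r,D(g,y))$ is positive, the party reads $g$ with this weight. It moves its pebble away from $g$ by $\rho=\max(0,\mu(r))$. Since $\rho<2$, the pebble stays on the same edge.

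For this party, a word with signature $(p,u)$, where $u\ne y$, *poses* the question $(p,u)$. A friendly word $F(p,\cdot,\cdot)$ with $p\ne y$ poses $(g,p)$. Words posing different questions are at least $1.46$ apart. The party replies by the first rule that applies:

1. If it is now unsure, send the plain word of its new question.
2. If $r$ is at distance less than $0.45$ from a friendly word posing $(g,u)$, send $F(g,u,w)$ with $w$ pointing toward $y$.
3. If $r$ is at distance less than $0.6$ from a word posing $(p,u)$, send $L(p,u;y,g)$.
4. Otherwise send $D(y,g)$.

In the first step, and after overwriting its register, a party sends the plain word of its current question.

Thus a signed word in transit has the sender's question as its signature. A full answer $F(p,u,w)$ in transit comes from a sure sender with guess $p$, and points toward that sender's register.

### 3.3 The gain in one step

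Fix $P$. Let $c$ be the word sent, so that $\alpha=\delta(c,r)$. The *gain* $G$ of the step is the sum of three terms:

- $\alpha$;
- the decrease in distance from the receiver's pebble to the sender's register;
- the step's contribution to $\sigma_P$.

Properties (D1)–(D3) imply the following.

**(O)** If the reply is a full answer, then there is no move and no read, so $G=\alpha$. Moreover, unless $c$ poses the answered question, $\alpha>1.01$, and even $\alpha>1.04$ when $c$ is not a light answer.

We claim that $G\ge v$, where the *value* $v$ of $c$ is given by this table.

| Receiver | Full answer to its question | Light answer to its question | Other signed word | Other full answer |
|---|---|---|---|---|
| unsure | $1$ | $0.56$ | $1/2+20\lambda$ | $0$ |
| wrong | $1+2\lambda$ | $0.56$ | $1/2-3\lambda$ | $0$ |

*Unsure receiver.* Call a signal helpful if its target is the sender's register or the neighbor leading to it. If $c$ is a signal, it is helpful and has radius $v$. So a helpful move, or no move, makes progress at least $v-\alpha$. Every unhelpful signal $c'$ satisfies $\delta(c,c')\ge v+\operatorname{rad}c'$ by (D1)–(D4). Following it makes progress at least $\delta(r,c')-\operatorname{rad}c'\ge v-\alpha$.

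*Wrong receiver.* The progress $\rho$ minus the read weight is at least $\mu(r)\ge\mu(c)-\alpha$. Hence $G\ge\mu(c)$. The first three entries now follow from (D1)–(D4), as does

$$G\ge 1/2+18\lambda\quad\text{if $c$ is an unfriendly full answer.}\tag{2}$$

For any full answer, the read weight is at most $\alpha$ by (D2). This gives the last entry.

*Right receiver.* Here $c$ is friendly and any read is true, so

$$G\ge\alpha-\rho\ge\min(\alpha,\operatorname{rad}c).\tag{3}$$

If both parties are right and the receiver is $P$, then also $G\ge1+2\lambda-\delta(c,D(g,y))$. In this situation we define $v=1+2\lambda$ for a plain word, $v=0.56$ for a light answer, and $v=0$ for a full answer. Again $G\ge v$.

### 3.4 The potential

We give the word in transit a *credit* $\chi$, and write $\chi'$ for the credit of the reply. We will show that, before any overwrite,

$$G+\chi'-\chi\ge \tfrac12+\lambda\cdot\mathbf 1[\text{the step has a read}].\tag{4}$$

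**Credits when some party is right.** Call that party the *helper*. If both are right, the helper is the party other than $P$. The remaining party is the *learner*.

- A word sent to the learner has credit $v-1/2-\lambda\cdot\mathbf 1[\text{the learner is sure}]$.
- A word sent to the helper has credit $0$ if it is signed, and $-0.02$ otherwise.

**Credits when neither party is right.**

| Type | Word | Credit |
|---|---|---|
| (a) | a full answer whose receiver is unsure or finds it friendly | $-0.505$ |
| (b) | from an unsure party to a sure party | $-4\lambda$ |
| (c) | signed, both parties sure, receiver not $P$ | $-8\lambda$ |
| (d) | signed, both parties sure, receiver $P$, not a light answer to $P$'s question | $-12\lambda$ |
| (e) | any other word | $0$ |

We verify (4) in three cases.

**The learner receives.** If its reply is signed, then $\chi'\ge0$. This includes the case where it becomes the helper, when $\chi'=1/2+\lambda$. So $G\ge v$ proves (4).

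If its reply is a full answer, then $\chi'=-0.02$. A word from a right sender poses no question, so (O) gives $G\ge v+0.02$, as required.

**The helper receives.** The word $c$ poses the learner's question if the learner is not right, and poses nothing otherwise. Put $\theta=1/2+10\lambda$ if $c$ is signed, and $\theta=0.49$ otherwise. Then $\chi\le0$ and $\theta-\chi\ge1/2+10\lambda$.

- Suppose the reply is a full answer, so there is no read. If $c$ poses the answered question, then $\chi'\ge1/2$ and $G\ge0$. Otherwise $G>1.01$ and $\chi'\ge-1/2-\lambda$.
- Suppose the reply is signed and $\alpha\ge\theta$. Then $G\ge\theta$ by (3). Also $\chi'\ge-4\lambda$, whether or not the helper remains sure.
- Suppose the reply is signed and $\alpha<\theta$, so the pebble does not move. If the learner is right, rule 4 applies and $\chi'=1/2+\lambda$. Otherwise $\alpha\ge0.45$, and the reply is a light answer to the learner's question. Then $G+\chi'\ge0.45+0.06-\lambda$.

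Each case gives (4).

**Neither party is right.** If the reply is a full answer and $\alpha>1.01$, then (4) follows from $\chi'\ge-0.505$ and $\chi\le0$.

Suppose the reply is a full answer and $\alpha\le1.01$. By (O), $c$ poses a question $(g,\cdot)$. The sender's register is not $g$, so $c$ is a friendly word $F(p,\cdot,\cdot)$, where $p$ is the sender's guess. The reply $F(g,p,\cdot)$ is unfriendly to that sender. Thus $\chi=-0.505$ and $\chi'=0$, which suffices.

Finally, suppose the reply is signed. Then $\chi'\ge-12\lambda$, including when the receiver becomes right. We go through the types of $c$.

- In type (a), $G\ge0$ suffices.
- In type (e), $G\ge1/2+18\lambda$ by the value table and (2).
- In types (b) and (d), $G\ge1/2-3\lambda$ and $\chi'\ge\chi+4\lambda$.
- In type (c), $G\ge\max(\alpha,1/2-3\lambda)$, which suffices if $\alpha\ge0.6$. Otherwise the receiver either becomes unsure or sends a light answer to $P$'s question. Both give $\chi'\ge\chi+4\lambda$.

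This proves (4).

Let $\Phi$ be $\chi$ minus the sum of the distances from each pebble to the other party's register. It ranges over an interval of some length $\Delta$ that depends only on $\Sigma$. By (4), the increase of $\Phi+\sigma_P$ in a step is at least $1/2-\alpha+\lambda\mathbf 1[\text{read}]$. An overwrite changes $\Phi$ by at most $\Delta$. Summing over $I$ proves Lemma 3. ∎

## 4. Proof of Proposition A

Choose the constants in this order:

$$\gamma=\lambda/128,\qquad m=\lceil36/\lambda\rceil+1,\qquad B=1+\lceil16(4m+6)/\lambda\rceil.$$

### 4.1 Records and registers

Each party keeps a growing list of *records*. A record holds a string and a pointer to a record. Record $0$ holds the empty string and points to itself. A *move* goes to the previous record, goes to the next record, or follows the pointer.

An *instruction* is a route of at most $B$ moves from the newest record, followed by an optional bit. It creates a record that points to the route's endpoint. The new record holds the endpoint's string, extended by the optional bit. Let $\Gamma$ be the finite set of instructions, and let $X_P$ be the set of nonempty strings in $P$'s records.

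A party whose instruction sequence is $\beta$ keeps $(s_{|\beta|},\mathrm{TC}(\beta))$ in its register, using (T1) and (T2). This fixes $\Sigma$, and then $M$ and $\Delta$. Put $\Lambda=\lceil4\Delta/\lambda\rceil$.

The parties run Lemma 3 for $\lfloor N/M\rfloor$ steps. After every $\Lambda$ of its own reads, a party *commits*: it appends one instruction and updates its register. Section 4.3 says which instruction it chooses.

Define $\Psi(I)=S(I)+\lambda R(I)/4$. An interval contains at most $R(I)/\Lambda+2$ commits, so Lemma 3 gives

$$\Psi(I)+\tfrac\lambda2R(I)\le\sigma_P(I)+\Lambda.\tag{5}$$

Since each read has weight at most $2$, it follows that

$$\Psi(I)\le(2k+3)\Lambda\quad\text{if some party commits at most $k$ times in $I$.}\tag{6}$$

### 4.2 Comparing two executions

We state the arguments for Alice. They are symmetric for Bob.

**Lemma 4.** Take two executions through step $t$ in which Alice has the same strategy and receives the same words. Let $t_*\le t$ be the last step after which Bob's two instruction sequences are equal, and let $I=(t_*,t]$. With primes marking the second execution,

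$$\Psi(I)+\Psi'(I)+\tfrac\lambda4(R(I)+R'(I))\le3\Lambda.$$

**Proof.** Split $I$ into maximal periods on which both of Bob's sequences are constant. Call a period a *collision* if his two register values are equal. Each sequence grows by at most $\ell:=(R(I)+R'(I))/\Lambda+1$ during $I$.

List the pairs $(i,j)$ of sequence lengths at the collisions, in time order. These pairs are distinct and nondecreasing. There are four kinds.

1. The index $i$ is the same as at the previous collision. Pairing the previous $j$ with the current $j$ gives a sequence as in (T2).
2. The index $j$ is the same as at the previous collision. This is symmetric.
3. Neither index repeats, and $i\ne j$. These pairs themselves form a sequence as in (T2).
4. Neither index repeats, and $i=j$. Here two different sequences have the same tree code symbol, so (T1) applies.

Each kind occurs at most $\gamma(\ell+1)$ times. So there are $z\le4\gamma(\ell+1)$ collisions.

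In a collision, Bob reads at most $\Lambda$ times in each execution. By (5) for Bob, the left side of (5), summed over the two executions, is at most $6\Lambda$.

The rest of $I$ consists of at most $z+1$ intervals. On these, each read by Alice is true in at most one execution, so $\sigma_A+\sigma'_A\le0$. By (5) for Alice, the corresponding sum is at most $2\Lambda$ per interval. Altogether,

$$\Psi(I)+\Psi'(I)+\tfrac\lambda2(R(I)+R'(I))\le8\Lambda z+2\Lambda\le\tfrac\lambda4(R(I)+R'(I))+3\Lambda.\qquad∎$$

### 4.3 Choosing instructions

Write $\Psi(t)=\Psi((0,t])$, and use the same convention for $S$ and $R$. Call $t$ *high* if $\Psi(t)\ge\Psi(t')-3\Lambda$ for all $t'\le t$.

When Alice commits at step $t$, she searches for an execution that is consistent with her view and in which $t$ is high. This search involves only commits made before step $t$, so it is well defined. She takes Bob's instruction sequence in that execution and deletes its last $m$ entries. If there is no such execution, she takes the empty sequence.

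Suppose $t$ is high in the real execution. Lemma 4 gives $R(I)+R'(I)\le36\Lambda/\lambda$, so each of Bob's two sequences grows by at most $m$ during $I$. Therefore:

**(H)** At a high commit, Alice obtains a true prefix of Bob's sequence that omits at most $2m$ instructions.

Among the decoded records, she picks the longest string consistent with her strategy. She appends her next bit if it is her turn, and calls the result $w$. Her *target* is the first of her records that holds the longest prefix of $w$ she has.

She takes a shortest route to the target. If it has at most $B$ moves, her instruction is that route together with the next bit of $w$, if there is one. Otherwise her instruction is the first $B$ moves, with no bit. This keeps $X_A$ prefix-closed and consistent with her strategy.

**Lemma 5.** Put $K=(4m+6)\Lambda$ and $\Theta(t)=S(t)+\lambda R(t)/8$. Let $j(t)=|X_A\cap X_B|$ after step $t$. Then $\Theta(t)\le2K(j(t)+1)$.

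**Proof.** Let $t_i$ be the first time at which $\Psi\ge iK$, and call $(t_i,t_{i+1}]$ an *epoch*. One step raises $\Psi$ by less than $1$.

By (6), each party commits in every epoch, and its last commit there is high. At that commit, $\Psi$ has risen by at least $K-1-3\Lambda$ since $t_i$. By (6) again, the other party has committed at least $2m$ times in between. By (H), the committing party therefore decodes all the records that the other party had at time $t_i$.

Let $\ell_P$ be the length of the longest prefix of $T$ in $P$'s records. Let $d_P$ be the route distance from $P$'s newest record to its first record holding that prefix. The index of this first record never decreases. A commit raises $d_P$ by at most one plus the increase of that index. So the total increase of $d_A+d_B$ through time $t$ is at most $2R(t)/\Lambda$.

At the start of an epoch, let $P$ be the party with smaller $\ell_P$. In a tie, let it be the party that speaks next. At its last commit in the epoch, its string $w$ is a prefix of $T$ longer than the initial $\ell_P$. Hence either $\ell_P$ increases during the epoch, or that commit lowers $d_P$ by at least $B-1$.

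The first alternative raises the nondecreasing quantity $2\min(\ell_A,\ell_B)+\mathbf 1[\ell_A\ne\ell_B]$, which is at most $2j(t)+1$. So at most

$$2j(t)+1+\frac{2R(t)}{\Lambda(B-1)}$$

epochs end by time $t$. By the choice of $B$, we get $\Psi(t)\le2K(j(t)+1)+\lambda R(t)/8$. ∎

### 4.4 Output

At the end, Alice finds an execution consistent with her view that maximizes the final value of $\Theta$. Call this maximum $\Theta^*$. It is at least the real final value $\Theta$.

She outputs the first $o=\max(0,\lfloor\Theta^*/2K\rfloor-1)$ bits of the longest string of $X_A\cap X_B$ in that execution. Lemma 5 guarantees that these bits exist.

Apply Lemma 4 to this execution and the real one. At time $t_*$ they have the same records, so they share a common string of length $j=j(t_*)$. Lemmas 4 and 5 give

$$\Theta+\Theta^*\le4K(j+1)+3\Lambda.$$

We have $a_A\ge\min(o,j)$ and $o\ge\Theta/2K-2$. If $o>0$, the display also gives $2j-o\ge\Theta/2K-O(1)$. So in all cases

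$$2a_A-o\ge\Theta/2K-O(1).$$

Finally, $S\ge(N-6e)/2M-1$ and $R\ge\Lambda(|X_A|+|X_B|)$. This proves (1) with constant loss.

Only strategies up to depth $N$ matter. In time $2^{2^{O(N)}}$ we can find the objects of (T1) and (T2) by exhaustive search and tabulate all decisions in time order. ∎

## 5. Proof of Proposition B

Let the given scheme have constants $\kappa$ and $\eta$, where we may assume $\eta\le1$. We may also assume that $N$ is large. Notation from Sections 3 and 4 is not used here. Put

$$\gamma=\eta/16,\quad b=\lceil4/\gamma\rceil,\quad k=\lceil\log_2N\rceil,\quad H=\lceil\log_bN\rceil,\quad \ell=2k^3,\quad w=k^4,$$

and let $\mathbb F=\mathrm{GF}(2^{3k^2})$. Split the communication into $\lfloor N/w\rfloor$ *windows* of $w$ bits. Each window runs the given scheme on an auxiliary protocol, defined in Section 5.2.

### 5.1 Tries and the stream code

A *chunk* is an $\ell$-bit string. Each party keeps a trie whose edges are labelled by pairs (window number, chunk). A node represents the concatenation of the chunks on its root path. These strings will be consistent with the party's strategy.

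Bob describes his trie in an append-only *stream* $x_1,x_2,\ldots\in\mathbb F^k$. An entry is either zero, called a *blank*, or a record giving a node's parent and label. A node is named by its position in the stream. The coordinates $x_{i,\nu}$ for a fixed $\nu\in[0,k)$ form *layer* $\nu$. We set $x_i=0$ for $i\le0$.

The *frontier* is a pair of nodes, one from each trie, found by the following *scan*. Start at the two roots and read Bob's stream in order. Advance both nodes whenever a record is a child of the current Bob node and the current Alice node has a child with the same label.

Both frontier nodes represent the same prefix of $T$. Since labels contain window numbers, later windows never change the result of scanning an existing part of the stream.

A *block of scale $r$* is an interval $(a,a+b^r]$ with $a$ divisible by $b^r$. For $i$ in this block, let $Q_{\nu,r,i}$ be the polynomial whose coefficients are layer $\nu$ on

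$$(a-b^r-3b^{r+3},\ a-b^r].$$

This polynomial depends on $i$ only through its block.

Fix disjoint sets $E_1,\ldots,E_N\subset\mathbb F$ of size $b^{10}$. The *check symbol* $y_i$ lists, for each integer $d$ with a nonempty sum and each $\zeta\in E_i$, the value

$$y_{i,d}(\zeta)=\sum_{\substack{0\le\nu<k,\ 0\le r\le H\\ r-5\nu=d}}Q_{\nu,r,i}(\zeta).\tag{7}$$

It has $O(k^3)$ bits and depends only on entries before position $i$.

### 5.2 Sessions

The auxiliary protocol of a window is a sequence of *sessions*. Its strategies are determined by the parties' states at the start of the window. Let $p$ be the stream length at that time. Session $j$ has four parts.

1. Bob sends $t=p+j$ and $y_t$, treating entries after $p$ as blanks.
2. Alice tries to decode the stream as in Sections 5.3 and 5.4, asking Bob for $O(k^2)$ of its bits. She announces the frontier she computes, or the two roots if she gives up.
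3. Each party selects a starting node. If an earlier session in this window's transcript had the same announcement, it uses the node it created in the latest such session. Otherwise it uses its announced node, or its root if the name is invalid.
4. They run the original strategies for $\ell$ bits from their starting nodes. Each tentatively creates a child labelled by the window number and these bits.

Pad a session to exactly $s=C_1\ell$ alternating bits, for a constant $C_1$, and follow it with $s$ zeros.

Let $X_P$ be $P$'s output set in a window. The sessions *recorded* by $P$ are the strings of $X_P$ whose length is a multiple of $2s$ and whose prescribed runs of $s$ zeros are intact. Different recorded sessions have disjoint sets of $s$ final prefixes, so there are at most $|X_P|/s$ of them.

At the end of the window, each party inserts the nodes created by its recorded sessions. Equal labels under the same parent are merged. If Bob recorded $q$ sessions, he appends $q$ blanks and then his new records, parents first. Alice adds the pair $(t,y_t)$ that she saw in each of her recorded sessions to a *table*. While decoding, she also uses the pairs in the current window's transcript.

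Let $q_P$ be the total number of sessions recorded by $P$. The final stream has length at most $2q_B$, and the final table has at most $q_A$ entries.

Call a session *common* if both parties record it. Common sessions lie on the true auxiliary transcript. Their positions $t$ are distinct, and we call them *good*. The blanks ensure that their symbols $y_t$ are correct for the final stream.

Call a common session *successful* if Alice announces the true frontier. The successful sessions of a window extend that frontier along a chain of true chunks in both tries. Later scans follow this whole chain, since only the true chunk is consistent with both strategies. Hence:

**(S)** Successful sessions create distinct prefixes of $T$, each present in both tries.

### 5.3 Decoding

Call a good position $t$ *regular* if, for every $1\le u\le t$, the interval $(t-u,t]$ contains at least $\gamma u$ good positions and at most $u/\gamma$ entries of the final table.

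For either condition, we can cover the positions that violate it by disjoint violating intervals, chosen greedily from the right. It follows that at most $2\gamma q_B+\gamma q_A$ good positions are irregular.

**Lemma 6.** In a common session with regular position $t$, Alice can recover $x_1,\ldots,x_{t-2b^2}$ by asking Bob for $O(k^2)$ bits.

**Proof.** Define

$$t_r=b^r\lfloor t/b^r\rfloor,\qquad z_r=t_r-2b^{r+2},\qquad J_r=(t_r-b^{r+2},\ t_r-2b^{r+1}].$$

Then $z_r\ge t-3b^{r+2}$ and $z_H\le0$.

*Stage* $(\nu,r)$ extends Alice's knowledge of layer $\nu$ from position $z_{r+1}$ to position $z_r$. It is trivial if $z_r\le0$. She performs the stages in increasing order of $\nu-r$, breaking ties by increasing $\nu$. In particular, stage $(\nu,r+1)$ precedes stage $(\nu,r)$.

Consider a nontrivial stage $(\nu,r)$, and assume that the earlier stages were correct. For $i\in J_r$, the sum (7) with $d=r-5\nu$ consists of terms $Q_{\nu+j,r+5j,i}$. Alice already knows every term with $j\ne0$:

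- For $j<0$, the term uses positions before $i\le z_{r-1}$. Stage $(\nu+j,r-1)$ has been performed.
- For $j>0$, it uses positions at most $t-b^{r+5j}\le t-3b^{r+j+3}\le z_{r+j+1}$. Stage $(\nu+j,r+j+1)$ has been performed.

She subtracts these terms from the table entries in $J_r$. At a good position, what remains is a list of correct evaluations of $Q_{\nu,r,i}$. All good positions up to $t$ are available to her, and her entries are a subset of the final table.

Apply regularity to $(t_r-b^{r+2},t]$. It shows that $J_r$ contains at least $\gamma b^{r+2}-3b^{r+1}\ge b^{r+1}$ good positions and at most $b^{r+3}$ entries. So one of its at most $b^2$ blocks of scale $r$ has at least $b^{r-1}$ good positions.

That block supplies at most $b^{r+13}$ points. At least $b^{r+9}$ of them lie on its polynomial, which has degree less than $3b^{r+3}$. Since $b\ge4$, (T3) applies.

Alice runs (T3) on each block of $J_r$ that has at most $b^{r+3}$ entries. The coefficient range of each block covers $(z_{r+1},z_r]$. Restricting the listed polynomials to this range gives $O(1)$ candidates, one of which is correct.

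While two different candidates remain, she asks Bob for a bit on which they differ and discards the candidates that disagree with his answer. The correct candidate survives. There are $O(k^2)$ stages, each using $O(1)$ queries. ∎

If the session's number in its window is at least $2b^2$, the recovered prefix contains all of $x_1,\ldots,x_p$. Alice can then compute the true frontier.

### 5.4 Sharing work between sessions

Decoding from scratch in every session would be too slow, so Alice caches large computations.

She stores strings as trees of blocks, with a deterministic dictionary that gives equal blocks equal names, as in [KMR72]. Reading an entry, truncating, appending a stored block, and locating a difference each take polylogarithmic time.

The rest of her work in a session consists of polylogarithmically many *tasks*:

1. Evaluate a scale-$r$ polynomial at all points of its block.
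2. Produce the candidate list of a stage $(\nu,r)$. The terms with $j>0$ are read from results of type 1, and those with $j<0$ are computed directly.
3. Run the scan across one block of scale $r$.

Such a task has *size* $b^r$. It costs $b^r\operatorname{polylog}N$, by fast multipoint evaluation and (T3).

A task is identified by its type, layer, scale and location, together with the names of the stream data and the scan state that it uses. The table is not part of its identity. Call a task *true* if these inputs are correct. For each type, layer and scale $r$, there are $O(N/b^r+1)$ true tasks. Their total size is therefore $O(k^2N)$.

Put $U=k^6$. Tasks of size less than $wU$ are executed on the spot. For a larger task, the session *requests* it and uses its most recent stored result. It gives up if there is none, or if a candidate list is empty.

At the end of each window, after updating her trie and table, Alice counts the requests made by her recorded sessions. She executes, or re-executes, each task that has received at least $\text{size}/U$ requests since its last execution. Stored results stay fixed during a window, so the auxiliary strategies are well defined.

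**Time.** Each request pays for $U\operatorname{polylog}N$ work. Each query to an auxiliary strategy takes polylogarithmic time, by replaying the window's transcript. Only transcripts of length at most $w$ matter, and both strategies can send zeros after that length.

Bob evaluates polynomials with $b^r\le w$ on demand. The larger ones involve only stream entries that are already fixed, so he evaluates each of them once on its block. The total time is as claimed in Proposition B.

**Sessions lost to caching.** Consider an unsuccessful common session that has a regular position and number at least $2b^2$. By the proof of Lemma 6, it meets a first stored result that is missing, is incorrect, or lacks the correct candidate. This result belongs to a large true task. Charge the session to that task.

From the end of that window onward, every execution of the task gives an adequate result. For type 2, the required good symbols remain in the table, and the regularity bound holds for the final table. For type 3, all the relevant windows are complete. Type 1 depends only on its inputs.

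So a task is charged at most $\text{size}/U+w\le2\,\text{size}/U$ times. This loses $O(k^2N/U)=o(N/\ell)$ sessions. The first $2b^2$ common sessions of each window account for another $O(N/w)=o(N/\ell)$. Adding the irregular positions, the number of unsuccessful common sessions is at most

$$2\gamma(q_A+q_B)+o(N/\ell).\tag{8}$$

### 5.5 Output

Let $X'_P$ be the set of nonempty prefixes of the strings in $P$'s trie. Then $|X'_P|\le\ell q_P\le N$.

Call a session recorded by $P$ *selected* if it is a prefix of its window's output $O_P$. A window has at most $|O_P|/2s$ selected sessions, and at least $a_P/2s-1$ of them are common. Sum (1) over the windows. This shows that twice the number of common selected sessions, minus the number of all selected sessions, is at least

$$\frac{N-6e}{2s\kappa}+\frac\eta2(q_A+q_B)-o(N/\ell).$$

Let $V$ be the set of strings created by $P$'s selected sessions, and let $v=|V\cap X'_A\cap X'_B|$. By (S), (8) and $\gamma=\eta/16$,

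$$2v-|V|\ge\frac{N-6e}{2s\kappa}+\frac\eta4(q_A+q_B)-o(N/\ell).\tag{9}$$

Party $P$ finds a string in its trie that has the largest number $v^*$ of prefixes in $V$. Its output $O'_P$ is the first $\max(0,2v^*-|V|)$ chunks of that string. This takes near-linear time.

The set $X'_A\cap X'_B$ is a single path, so $v^*\ge v$. The chosen string shares at least $v+v^*-|V|$ members of $V$ with that path, and therefore follows it for at least that many chunks. Consequently

$$2a'_P-|O'_P|\ge\ell\,(2v-|V|).$$

Together with (9), this is (1) with $\kappa'=2C_1\kappa$, $\eta'=\eta/4$ and loss $o(N)$. ∎
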